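\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\m}{\mathfrak m}
\newcommand{\uu}{\mathbf u}
\newcommand{\vv}{\mathbf v}
\newcommand{\ee}{\mathbf e}
\newcommand{\II}{\mathcal I}
\newcommand{\eps}{\varepsilon}
\newcommand{\Spl}{{\sf Spl}}
\newcommand{\Lip}{{\rm Lip}_1}
\newcommand{\Var}{{\rm Var}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\title[Dimension-free almost splitting]{Dimension-free almost splitting for Bakry--\'Emery\\ log-Sobolev and Talagrand inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a weighted Riemannian manifold with ${\rm Ric}+\nabla^2V\ge g$ and spectral gap at most $1+\eps$ lies within distance $C\sqrt\eps$ of the product of a Gaussian line with a metric probability space. The distance is the $L^1$ form of Gromov's observable distance, the constant $C$ is universal, and the exponent $1/2$ is optimal. We also split off several Gaussian factors. As an application, one nontrivial near-extremizer of the log-Sobolev, Talagrand or isoperimetric inequality forces the whole manifold to be almost a product, with estimates that are independent of the dimension.
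\end{abstract}

\maketitle

\section{Introduction and Main Results}

The Bakry--\'Emery criterion \cite{BE} produces, from a single curvature bound, a family of functional inequalities with dimension-free constants. Let $(M,g)$ be a smooth, connected, complete Riemannian manifold with distance $d$, and let ${\rm d}\mu=e^{-V}{\rm dvol}$ be a probability measure with $V$ smooth. We call $M=(M,g,\mu)$ a \textit{Bakry--\'Emery manifold} if
\begin{equation}\label{BE}
{\rm Ric}+\nabla^2V\ge g;
\end{equation}
any other positive lower bound reduces to this one by scaling. Such a space satisfies the Poincar\'e, log-Sobolev, Talagrand and isoperimetric inequalities with the Gaussian constants, see \cite{BGL,BL,OV}.

These inequalities are rigid: a nontrivial extremizer exists only if $M$ splits off a Gaussian line. This is due to Cheng and Zhou \cite{CZ} for the spectral gap and to Ohta and Takatsu \cite{OT} for the log-Sobolev inequality; see \cite{GKKO,Han} for isoperimetry and for nonsmooth spaces. On $\R^n$, Krist\'aly and P\^irvuceanu \cite{KP} found the same Gaussian factor in the equality cases of Talagrand's inequality and of Hopf--Lax hypercontractivity.

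Stability therefore raises two questions. The first concerns the shape of a near-extremizer. On $\R^n$ it was treated in \cite{KP} with the exponent $1/19$, which Machado and Ramos \cite{MR} improved to $1/2$; for the Gaussian log-Sobolev inequality there is a dimension-free estimate \cite{DEFFL}. The second concerns the space:
\begin{center}
\textit{Does a near-extremizer force $M$ to be almost a product with a Gaussian line?}
\end{center}

For Euclidean space and the spectral gap, De Philippis and Figalli \cite{DF} gave a positive answer, and Courtade and Fathi \cite{CF} obtained a dimension-free one. There the metric is a product from the outset, and only the measure has to be split. On manifolds, a quantitative form of log-Sobolev rigidity was posed as a problem in \cite{OT}. Mai and Ohta \cite{MO}, Bertrand and Fathi \cite{BF}, and Fathi and Violo \cite{FV} have since shown that certain functions attached to a near-extremizer have almost the same law as in the Gaussian model. These results describe finite-dimensional images of $M$ and do not give a product structure. The almost splitting theory of Cheeger and Colding \cite{CC} does not apply either, since it relies on volume doubling and the segment inequality, which require a dimension bound.

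We answer the second question on all Bakry--\'Emery manifolds. To our knowledge, a dimension-free almost splitting theorem was not previously known in this class, even in qualitative form.

\subsection{Almost splitting}
Bakry--\'Emery manifolds of unbounded dimension are not precompact in the measured Gromov--Hausdorff topology. The standard way to compare such spaces is Gromov's concentration topology, which compares their Lipschitz functions, see \cite{Gromov,Shioya,FS}.

By a metric probability space $X$ we mean a complete separable metric space with a Borel probability measure of finite first moment. We write $\Lip(X)$ for its real $1$-Lipschitz functions. A \textit{$\Delta$-matching} between $X$ and $X'$ is a coupling $(x,x')$ of their measures such that for every $F\in\Lip(X)$ there is $F'\in\Lip(X')$ with
$$\E|F(x)-F'(x')|\le\Delta,$$
and conversely. Let $d_{\rm obs}(X,X')$ be the infimum of such $\Delta$. Gromov's observable distance uses the Ky Fan metric in place of the $L^1$ norm, so it is at most $d_{\rm obs}^{1/2}$.

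Let $\gamma_k$ be the standard Gaussian measure on $\R^k$, and put $\gamma=\gamma_1$ and $\Gamma^k=(\R^k,|\cdot|,\gamma_k)$. Products carry the $\ell^2$-product metric and the product measure. We introduce the \textit{splitting defect}
$$\Spl(M):=\inf_Y d_{\rm obs}(M,Y\times\Gamma^1),$$
where $Y$ ranges over all metric probability spaces. Taking $Y$ to be a point and using the Poincar\'e inequality, we see that $\Spl(M)\le1$. We denote by $\lambda_1\ge1$ the spectral gap of $M$.

\begin{theorem}\label{main}{\rm (Almost splitting)} There is a universal constant $C>0$ such that the following statements hold for every Bakry--\'Emery manifold $M$.
\begin{enumerate}
\item[(i)] {\rm (Stability)} Let $0<\eps\le1$, and let $v\in W^{1,2}(\mu)$ satisfy
$$\int v\dd\mu=0,\qquad\int v^2\dd\mu=1,\qquad\int|\nabla v|^2\dd\mu\le1+\eps.$$
Then there are a metric probability space $Y$ and a $C\sqrt\eps$-matching $(x,(y,z))$ between $M$ and $Y\times\Gamma^1$ such that $\E|v(x)-z|\le C\sqrt\eps$. In particular,
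\begin{equation}\label{split}
\Spl(M)\le C\sqrt{1-1/\lambda_1}.
\end{equation}
\item[(ii)] {\rm (Converse)} One has $1-1/\lambda_1\le C\,\Spl(M)\sqrt{\log(e/\Spl(M))}$.
\item[(iii)] {\rm (Optimality)} The exponent $1/2$ in \eqref{split} cannot be increased, even among three-dimensional manifolds.
\end{enumerate}
\end{theorem}

Here and below, expressions such as $t\sqrt{\log(e/t)}$ are extended by $0$ at $t=0$. Thus a sequence of Bakry--\'Emery manifolds, of arbitrary dimensions, satisfies $\lambda_1\to1$ if and only if it asymptotically splits off a Gaussian line. Several near-extremizers produce several factors:

\begin{theorem}\label{several}{\rm (Several Gaussian factors)} Let $k\ge2$ and $0<\eps\le1$. Let $M$ be a Bakry--\'Emery manifold, and let $v_1,\dots,v_k\in W^{1,2}(\mu)$ be orthonormal in $L^2(\mu)$, with mean zero and $\int|\nabla v_i|^2\dd\mu\le1+\eps$. Then there are a metric probability space $Y$ and a $C_k\eps^{1/(k+3)}$-matching $(x,(y,z))$ between $M$ and $Y\times\Gamma^k$ such that $\vv=(v_1,\dots,v_k)$ satisfies $\E|\vv(x)-z|\le C_k\eps^{1/(k+3)}$. The constant $C_k$ depends only on $k$.
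\end{theorem}

The proof adds a Gaussian variable $s$ to $M$ and rotates it into a regularization $u$ of $v$. We use a flow on $M\times\R$ that preserves the measure exactly and the metric approximately. A quarter turn carries a slice $M\times\{a\}$ close to $\{u=a\}\times\R$, which is the desired product. The difficulty is that the Hessian of $u$ is small only in $L^2$, while a slice has measure zero. We thicken the slice to a slab of width $\sqrt\eps$ and show that optimal transport rays joining points of the slab stay, on average, within distance $C\sqrt\eps$ of it. Their deviation is controlled by the same integral as the distortion of distances, and the estimate closes without loss in the exponent.

The flow is modelled on the Gaussian rotation of Maurey and Pisier \cite{Pisier}. Differentiating transport distances along a flow is familiar from exact splitting theorems, see \cite{GKKO}. We also use Klartag's needle decomposition \cite{Klartag}.

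\subsection{Log-Sobolev, Talagrand and isoperimetric inequalities}
Let $\nu=f\mu$ be a probability measure with finite relative entropy $D(\nu\|\mu)=\int f\log f\dd\mu$. As in \cite{KP}, consider the nonnegative deficits
$$\delta^{\sf LSI}(\nu):=2\int|\nabla\sqrt f|^2\dd\mu-D(\nu\|\mu),\qquad\delta^{\sf Tal}(\nu):=D(\nu\|\mu)-\tfrac12W_2^2(\nu,\mu),$$
the first being infinite unless $\sqrt f\in W^{1,2}(\mu)$. Let $\Phi$ be the distribution function of $\gamma$, and let $\II=\Phi'\circ\Phi^{-1}$. We write $\mu^+(A)=\liminf_{r\to0^+}(\mu(A_r)-\mu(A))/r$, where $A_r$ is the open $r$-neighborhood of $A$.

\begin{theorem}\label{deficits}{\rm (Deficit estimates)} There is a universal constant $c>0$ such that the following statements hold for every Bakry--\'Emery manifold $M$, with
$${\sf S}:=\frac{\Spl(M)^2}{\log(e/\Spl(M))}.$$
\begin{enumerate}
\item[(i)] {\rm (Isoperimetry)} Every Borel set $A$ with $\mu(A)=p\in(0,1)$ satisfies
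$$\mu^+(A)\ge\II(p)\Big(1+\frac{c\,{\sf S}}{1+\Phi^{-1}(p)^2}\Big).$$
\item[(ii)] {\rm (Log-Sobolev and Talagrand)} Every probability measure $\nu=f\mu$ of finite relative entropy satisfies
$$\min\{\delta^{\sf LSI}(\nu),\delta^{\sf Tal}(\nu)\}\ge c\,{\sf S}\,\|f-1\|_{L^1(\mu)}^2.$$
\item[(iii)] {\rm (Optimality)} The power $2$ of $\Spl(M)$ in {\rm (ii)} cannot be decreased.
\end{enumerate}
\end{theorem}

For instance, if a measure with $\|f-1\|_{L^1(\mu)}\ge1/10$ has either deficit at most $\delta\le1$, then
$$\Spl(M)\le C\sqrt{\delta\log(e/\delta)}.$$
No log-concavity, Lipschitz or moment bound on $f$ is required.

\begin{remark}\rm
The factor $Y$ that we construct is $(M,d)$ with a new measure, concentrated near a level set of $u$. We do not assert a curvature bound for $Y$. Nor do we claim that the exponent in Theorem \ref{several} or the logarithm in Theorem \ref{deficits} is optimal.
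\end{remark}

Section \ref{sec2} collects the estimates on near-extremizers and transport rays that we need. Theorems \ref{main} and \ref{several} are proved in Section \ref{sec3}, and Theorem \ref{deficits} in Section \ref{sec4}. The letters $c,C$ denote positive constants that may change from line to line and depend at most on $k$.

\section{Preliminaries}\label{sec2}

\subsection{Near-extremizers of the Poincar\'e inequality}
Let $L=\Delta_g-\langle\nabla V,\nabla\,\cdot\,\rangle$ and $P_t=e^{tL}$. Besides $\lambda_1\ge1$, we use the following standard consequences of \eqref{BE}, see \cite{BGL}:
\begin{equation}\label{standard}
\|\nabla^2u\|_2^2\le\|Lu\|_2^2-\|\nabla u\|_2^2,\qquad|\nabla P_1u|\le e^{-1}P_1|\nabla u|,\qquad\|P_1u\|_4\le\|u\|_2.
\end{equation}
They hold for $u$ in the domain of $L$, in $W^{1,2}(\mu)$ and in $L^2(\mu)$, respectively. Tensors carry the Hilbert--Schmidt norm. We also use the concentration bound
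\begin{equation}\label{conc}
\mu\big(|F-\textstyle\int F\dd\mu|>r\big)\le2e^{-r^2/2},\qquad F\in\Lip(M).
\end{equation}

\begin{proposition}\label{regular}
Let $k\ge1$, and let $\vv$ be as in Theorem \ref{main}/{\rm (i)} or Theorem \ref{several}. There is a smooth map $\uu=(u_1,\dots,u_k)$ on $M$ such that, with $G=(\langle\nabla u_i,\nabla u_j\rangle)_{i,j}$ and $\ee=L\uu+\uu$,
$$\|\uu-\vv\|_2+\|\nabla^2\uu\|_2+\|G-{\rm Id}\|_2+\|\ee\|_2+\|\nabla\ee\|_2\le C\sqrt\eps.$$
\end{proposition}

\begin{proof}
The operator $\mathcal A=-L-1$ is nonnegative on functions of mean zero, and its quadratic form at $v_i$ is at most $\eps$. Let $u_i$ be the projection of $v_i$ onto the spectral subspace $\mathcal H$ of $\mathcal A$ associated with $[0,1]$. Then $\|u_i-v_i\|_2^2\le\eps$, and $u_i$ is smooth by elliptic regularity. Each $u=\sum c_iu_i$ with $\sum c_i^2=1$ satisfies
\begin{equation}\label{good}
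u\in\mathcal H,\qquad\langle\mathcal Au,u\rangle\le C\eps,\qquad\big|\|u\|_2^2-1\big|\le C\eps.
\end{equation}

Consider any $u$ with these properties. The spectral theorem and \eqref{standard} give
$$\|\nabla^2u\|_2^2+\|\mathcal Au\|_2^2+\|\nabla\mathcal Au\|_2^2\le C\eps,\qquad\big|\|\nabla u\|_2^2-1\big|\le C\eps.$$
Since $|\nabla|\nabla u||\le|\nabla^2u|$, the Poincar\'e inequality yields $\||\nabla u|-1\|_2\le C\sqrt\eps$. The function $\tilde u=e^{\mathcal A}u$ also satisfies \eqref{good}, and $u=eP_1\tilde u$. Hence $|\nabla u|\le P_1|\nabla\tilde u|$, and
$$\|(|\nabla u|-1)_+\|_4\le\|P_1(|\nabla\tilde u|-1)_+\|_4\le C\sqrt\eps.$$
As $|t^2-1|\le2|t-1|+(t-1)_+^2$ for $t\ge0$, we obtain $\||\nabla u|^2-1\|_2\le C\sqrt\eps$. Polarization gives the bound on $G$.
\end{proof}

\subsection{Needles and transport rays}
Let $(N,g,\m)$ be a Bakry--\'Emery manifold of dimension at least two. A \textit{transport ray} of $\psi\in\Lip(N)$ is a maximal nontrivial minimizing geodesic along which $\psi$ has slope one. An interior point of a ray lies on no other ray.

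\begin{theorem}[Klartag {\cite[Theorems 1.2, 1.4 and 1.5]{Klartag}}]\label{needles}
Let $\phi$ be bounded and measurable, with $\int\phi\dd\m=0$. There are a maximizer $\psi$ of $\int F\phi\dd\m$ over $F\in\Lip(N)$ and a disintegration $\m=\int\m_I\,q({\rm d}I)$ into probability measures on the pieces $I$ of a partition of $N$, with the following properties for $q$-a.e.\ $I$.
\begin{enumerate}
\item[(a)] $\int\phi\dd\m_I=0$.
\item[(b)] The piece $I$ is a point or the interior of a transport ray of $\psi$. In the latter case $\m_I$ has a density $e^{-U}$ with $U''\ge1$ in the arclength parameter $\psi$.
\end{enumerate}
\end{theorem}

The next statement combines this decomposition with the ray-monotone solution of Monge's problem \cite{FM} and McCann's estimate for interpolating densities \cite{McCann}; compare also \cite{Santambrogio}. For a constant-speed geodesic $\xi:[0,1]\to N$ of length $\ell=\ell(\xi)$, we put
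$$D_\tau:=\tau(1-\tau)\ell^2.$$

\begin{proposition}\label{plan}
Let $|\phi|\le K$ and $\int\phi\dd\m=0$. There is a finite measure $\Pi$ on minimizing geodesics whose endpoint marginals are $\phi_+\m$ and $\phi_-\m$, such that
$$\int\ell\dd\Pi=\sup_{F\in\Lip(N)}\int F\phi\dd\m$$
and, for every $\tau\in[0,1]$ and every Borel function $Z\ge0$,
\begin{equation}\label{density}
\int Z(\xi_\tau)\,e^{D_\tau/2}\dd\Pi\le K\int Z\dd\m.
\end{equation}
\end{proposition}

\begin{proof}
Apply Theorem \ref{needles}. By (a), $\phi$ vanishes a.e.\ on the pieces that are points. On a needle $I$ with density $\rho=e^{-U}$, let $t_0(r)$ and $t_1(r)$ be the quantile functions of $\phi_+\m_I$ and $\phi_-\m_I$, defined for $0<r<\int\phi_+\dd\m_I$. Let $\Pi$ be the image of ${\rm d}r\,q({\rm d}I)$ under the map that assigns to $(r,I)$ the geodesic $t_\tau(r)=(1-\tau)t_0(r)+\tau t_1(r)$.

By Kantorovich duality, a $W_1$-optimal plan between $\phi_+\m$ and $\phi_-\m$ is carried by pairs with $\psi(p)-\psi(p')=d(p,p')>0$. For almost every such pair both points are interior points of rays, so they lie in the same needle. Disintegrating the plan shows that $\phi_+\m_I$ stochastically dominates $\phi_-\m_I$, that is, $t_0\ge t_1$. Hence $\int\ell\dd\Pi=\int\psi\phi\dd\m$.

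Since $\phi_\pm\le K$, we have $t_i'\ge1/(K\rho(t_i))$ a.e.\ for $i=0,1$. The inequality $U''\ge1$ therefore gives
$$t_\tau'\ge(t_0')^{1-\tau}(t_1')^\tau\ge\frac1{K\rho(t_0)^{1-\tau}\rho(t_1)^\tau}\ge\frac{e^{D_\tau/2}}{K\rho(t_\tau)}.$$
As $t_\tau$ is nondecreasing, it follows that $\int Z(t_\tau)e^{D_\tau/2}\dd r\le K\int Z\dd\m_I$. Integration in $I$ proves \eqref{density}.
\end{proof}

\section{Almost splitting: proof of Theorems \ref{main} and \ref{several}}\label{sec3}

We prove Theorem \ref{main}/(i) and Theorem \ref{several} together in \S\S\ref{rotation}--\ref{conclusion}. Set
$$\eta=\sqrt\eps\quad\text{if }k=1,\qquad\eta=\eps^{1/(k+3)}\quad\text{if }k\ge2.$$
In both cases $\sqrt\eps\le\eta\le1$ and $\eps\eta^{-k}\le\eta$.

\subsection{A measure-preserving rotation}\label{rotation}
The product $N=M\times\R^k$ with $\m=\mu\otimes\gamma_k$ is a Bakry--\'Emery manifold. We write its points as $p=(x,s)$. With $\uu$ from Proposition \ref{regular}, define
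$$X=\sum_{i=1}^k\big(s_i\nabla u_i+(Lu_i)\,\partial_{s_i}\big),\qquad w_\theta=s\cos\theta+\uu\sin\theta.$$
The weighted divergence of $X$ is $\sum_i(s_iLu_i-s_iLu_i)=0$, so its local flow $\Psi_\theta$ preserves $\m$. Since $|X|\in L^1(\m)$, almost every trajectory has finite length over bounded parts of its interval of existence. By completeness, $\Psi_\theta$ is defined a.e.\ for all $\theta\in\R$.

All errors will be bounded by the positive continuous function
$$h=(1+|s|)\big(\sqrt\eps+|\nabla^2\uu|+|G-{\rm Id}|+|\ee|+|\nabla\ee|\big)$$
and by its integral along a quarter turn, $R(p)=\int_0^{\pi/2}h(\Psi_\theta p)\dd\theta$. Proposition \ref{regular} gives
\begin{equation}\label{h}
\int h^2\dd\m\le C\eps,\qquad\int R\dd\m\le C\sqrt\eps.
\end{equation}
For a tangent vector $b=(b_M,b_s)$ of $N$, one computes
$$\langle\nabla_bX,b\rangle=\sum_i\big(s_i\nabla^2u_i(b_M,b_M)+b_{s,i}\langle\nabla e_i,b_M\rangle\big).$$
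Consequently,
\begin{equation}\label{killing}
|\langle\nabla_bX,b\rangle|\le h|b|^2,\qquad|\nabla^2w_\theta(b,b)|\le h|b|^2.
\end{equation}
Along the flow, $\dot s=-\uu+\ee$ and $\dot\uu=Gs$. Thus, for any fixed $\alpha$,
$$\frac{\rm d}{{\rm d}\theta}w_{\alpha+\theta}(\Psi_\theta p)=\cos(\alpha+\theta)\,\ee+\sin(\alpha+\theta)\,(G-{\rm Id})s,$$
and hence
\begin{equation}\label{track}
|w_{\alpha+\theta}(\Psi_\theta p)-w_\alpha(p)|\le R(p),\qquad0\le\theta\le\pi/2.
\end{equation}
In particular, if $\Psi_{\pi/2}(x_0,s_0)=(x_1,s_1)$, then the choices $\alpha=0$ and $\alpha=\pi/2$ give
\begin{equation}\label{swap}
|\uu(x_1)-s_0|\le R(x_0,s_0),\qquad|s_1+\uu(x_0)|\le R(x_0,s_0).
\end{equation}

\subsection{Choice of a slab}
For $a\in Q=[-1,1]^k$, let $B_a\subset\R^k$ be the ball with center $a$ and radius $\eta$, and put
$$\sigma^a=\frac{\mathbf 1_{B_a}(s)}{\gamma_k(B_a)}\,\m,\qquad H_\theta(a)=\int h\exp\Big(-\frac{|w_\theta-a|}{8h}\Big)\dd\m.$$
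Then $\sigma^a\le K\m$, where $K=C\eta^{-k}$. We claim that some $a\in Q$ satisfies
\begin{gather}
\int R\dd\sigma^a\le C\sqrt\eps,\qquad\int_0^{\pi/2}H_\theta(a)\dd\theta\le C\eps,\label{choice}\\
K\int\big|\mathbf 1_{B_a}(\uu\circ\Psi_{\pi/2})-\mathbf 1_{B_a}(s)\big|\dd\m\le C\sqrt\eps/\eta.\label{choiceTV}
\end{gather}
Indeed, $\int_Q\sigma^a\dd a\le C\m$, and for all $w,w'\in\R^k$,
$$\int_Qe^{-|w-a|/(8h)}\dd a\le C\min\{1,h^k\}\le Ch,\qquad\int_Q|\mathbf 1_{B_a}(w)-\mathbf 1_{B_a}(w')|\dd a\le C\eta^{k-1}|w-w'|.$$
By \eqref{h} and \eqref{swap}, all three bounds hold on average over $Q$. Markov's inequality then gives a single $a$ that satisfies all of them.

Fix this $a$, and let $\sigma_\theta=(\Psi_\theta)_\#\sigma^a$. By the invariance of $\m$, \eqref{track} and \eqref{choice},
\begin{equation}\label{slab}
\sigma_\theta\le K\m,\qquad\int|w_\theta-a|\dd\sigma_\theta\le C\eta,\qquad0\le\theta\le\pi/2.
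\end{equation}

\subsection{Distortion of the slab}
The following estimate is the central step of the proof.

\begin{proposition}\label{key}
Let $\beta$ be measurable, with $|\beta|\le1$ and $\int\beta\dd\sigma_0=0$, and put
$$W(\theta)=\sup_{F\in\Lip(N)}\int\beta\cdot(F\circ\Psi_\theta)\dd\sigma_0.$$
Then $|W(\pi/2)-W(0)|\le C\eta$.
\end{proposition}

\begin{proof}
Let $E_j$ be the set of points whose trajectories over $[0,\pi/2]$ stay in the closed ball of radius $j$ about a base point. Let $c_j$ be the $\sigma_0$-average of $\beta$ on $E_j$. The functions $(\beta-c_j)\mathbf 1_{E_j}/(1+|c_j|)$ satisfy the hypotheses and converge to $\beta$ a.e. The corresponding values $W(\theta)$ converge as well, because $\sigma_\theta$ has a finite first moment. We may therefore assume that $\beta$ vanishes outside some $E_j$. Then $W$ is Lipschitz on $[0,\pi/2]$.

Fix a point $\theta\in(0,\pi/2)$ at which $W$ is differentiable, and write $(\Psi_\theta)_\#(\beta\sigma_0)=\phi\m$. Then $|\phi|\m\le\sigma_\theta\le K\m$. Let $\Pi$ be given by Proposition \ref{plan}. Its geodesics lie in a compact set, and $\int\ell\dd\Pi=W(\theta)$. Put
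$$\Theta=\sup_{0\le\tau\le1}\int(1+D_\tau)\,h(\xi_\tau)\dd\Pi<\infty.$$

We first show that $\Theta$ controls the distortion. For small $t$ of either sign, \eqref{killing} gives
$$W(\theta+t)\le\int{\rm length}(\Psi_t\circ\xi)\dd\Pi\le W(\theta)+|t|\int_0^1\!\!\int\ell\,h(\xi_\tau)\dd\Pi\dd\tau+O(t^2).$$
Since $\ell\le(1+D_\tau)/(2\sqrt{\tau(1-\tau)})$, it follows that
\begin{equation}\label{derivative}
|W'(\theta)|\le\tfrac\pi2\,\Theta.
\end{equation}

Next we show that $\Theta$ controls how far the geodesics move from the slab. Put $r=|w_\theta-a|$. The Dirichlet Green function of $[0,1]$ at $(\tau,\tau')$ is at most $\tau'(1-\tau')$. Hence the second bound in \eqref{killing} implies
$$r(\xi_\tau)\le r(\xi_0)+r(\xi_1)+\int_0^1D_{\tau'}\,h(\xi_{\tau'})\dd\tau'.$$
The sum of the endpoint marginals of $\Pi$ is at most $\sigma_\theta$. By \eqref{slab},
\begin{equation}\label{deviation}
\int r(\xi_\tau)\dd\Pi\le C\eta+\Theta.
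\end{equation}

To close the estimate, note that for all real $D,r\ge0$ and $h>0$,
\begin{equation}\label{elementary}
(1+D)h\le\frac r2+3h\,e^{-r/(8h)}e^{D/2}.
\end{equation}
This is clear if $r\ge2(1+D)h$. Otherwise the last term is at least $3he^{(D-1)/4}\ge(1+D)h$. We apply \eqref{elementary} at $\xi_\tau$ with $D=D_\tau$ and integrate. By \eqref{deviation} and \eqref{density},
$$\Theta\le\tfrac12(C\eta+\Theta)+3KH_\theta(a).$$
Thus $\Theta\le C\eta+6KH_\theta(a)$. Integrating \eqref{derivative} in $\theta$ and using \eqref{choice}, we conclude that
$$|W(\pi/2)-W(0)|\le C(\eta+\eps\eta^{-k})\le C\eta.\qedhere$$
\end{proof}

\subsection{The rotated slab is almost a product}
Let $\mu_Y$ be the marginal of $\sigma_{\pi/2}$ on $M$, so that $\mu_Y\le K\mu$.

\begin{proposition}\label{product}
One has $W_1(\sigma_{\pi/2},\mu_Y\otimes\gamma_k)\le C\eta$.
\end{proposition}

\begin{proof}
\textit{The case $k=1$.} Write $u=u_1$. Let $x$, $s_0$ and $s'$ be independent, with laws $\mu$, $\gamma(\,\cdot\,|B_a)$ and $\gamma$. Consider the three quarter turns
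$$(y,\cdot)=\Psi_{\pi/2}(x,s_0),\qquad(\bar x,\cdot)=\Psi_{\pi/2}(x,s'),\qquad(\bar y,\bar s)=\Psi_{\pi/2}(\bar x,s_0).$$
The point $\bar x$ has law $\mu$ and is independent of $s_0$. Therefore $(\bar y,\bar s)$ has law $\sigma_{\pi/2}$, while $(y,-s')$ has law $\mu_Y\otimes\gamma$. Put $\bar R=R(x,s_0)+R(x,s')+R(\bar x,s_0)$. By \eqref{h}, \eqref{choice} and \eqref{swap},
$$\E\bar R\le C\sqrt\eps,\qquad|\bar s+s'|\le\bar R,\qquad|u(y)-u(\bar y)|\le\bar R.$$

The $M$-component of $X$ is $s\nabla u$, so all three trajectories project into the integral curve of $\nabla u$ through $x$. If $\nabla u(x)=0$, then $y=\bar y$. Otherwise let $l$ be the arclength parameter on this curve, oriented by $\nabla u$. Along each trajectory,
$$\Big|\frac{\rm d}{{\rm d}\theta}(l-u)\Big|=|s|\,\big||\nabla u|-|\nabla u|^2\big|\le|s|\,\big|1-|\nabla u|^2\big|\le h.$$
Following the three trajectories from $y$ to $\bar y$, we obtain
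$$d(y,\bar y)\le|l(y)-l(\bar y)|\le|u(y)-u(\bar y)|+\bar R\le2\bar R.$$
Our coupling thus has cost at most $3\E\bar R\le C\eta$.

\textit{The case $k\ge2$.} The measure $\gamma_k(B_a)^{-1}\mathbf 1_{B_a}(\uu)\,\m$ has the form $\mu'\otimes\gamma_k$. By \eqref{choiceTV} and the invariance of $\m$, it differs from $\sigma_{\pi/2}$ by at most $C\sqrt\eps/\eta$ in total variation. The same then holds for the marginals $\mu'$ and $\mu_Y$, and hence for $\sigma_{\pi/2}$ and $\mu_Y\otimes\gamma_k$. Both of the latter measures are at most $K\m$. If $F\in\Lip(N)$ has $\m$-mean zero, splitting the integral at $|F|=r$ and using \eqref{conc} gives
$$\int F\dd(\sigma_{\pi/2}-\mu_Y\otimes\gamma_k)\le Cr\sqrt\eps/\eta+CKe^{-r^2/4}.$$
Take $r=3\sqrt{\log(e/\eps)}$. Since $\sqrt\eps/\eta^2\le\eps^{1/10}$ and $K\le C/\eps$, the right-hand side is at most $C\eta$.
\end{proof}

\subsection{Construction of the matching (Theorems \ref{main}/(i) and \ref{several})}\label{conclusion}
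Let $p_0=(x,s_0)$ have law $\sigma_0$, so that $x$ has law $\mu$, and let $p_1=\Psi_{\pi/2}(p_0)$. The sets
$$\mathcal C_i=\{F(p_i):F\in\Lip(N)\}\subset L^1(\sigma_0),\qquad i=0,1,$$
are convex and invariant under adding constants. By the Hahn--Banach theorem,
$${\rm dist}_{L^1}(Z,\mathcal C_i)=\sup_{|\beta|\le1,\ \E\beta=0}\Big(\E[\beta Z]-\sup_{Z'\in\mathcal C_i}\E[\beta Z']\Big).$$
Proposition \ref{key} therefore shows that each element of either set is within $L^1$-distance $C\eta$ of the other set.

Let $Y=(M,d,\mu_Y)$. By Proposition \ref{product} and the gluing lemma, we may add a random point $(y,z)$ of law $\mu_Y\otimes\gamma_k$ such that $\E\,d_N(p_1,(y,-z))\le C\eta$. Moreover, $d_N(p_0,(x,a))\le\eta$. Replacing $p_1$ by $(y,-z)$ and $p_0$ by $(x,a)$ thus changes each $1$-Lipschitz function by at most $C\eta$ in $L^1$. The functions $F(\cdot,a)$ with $F\in\Lip(N)$ are exactly the elements of $\Lip(M)$, and the reflection $z\mapsto-z$ is an isometry. Hence $(x,(y,z))$ is a $C\eta$-matching between $M$ and $Y\times\Gamma^k$.

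Finally, Proposition \ref{regular}, \eqref{swap} and \eqref{choice} give $\E|\vv(x)-z|\le C\eta$. If $\lambda_1<2$, letting $\eps\downarrow\lambda_1-1$ proves \eqref{split}. If $\lambda_1\ge2$, it follows from $\Spl(M)\le1$. \qed

\subsection{The converse estimate (Theorem \ref{main}/(ii))}
Let $(x,(y,z))$ be a $\Delta$-matching between $M$ and $Y\times\Gamma^1$, with $0<\Delta\le1$. Choose $F_0\in\Lip(M)$ with $\E|F_0(x)-z|\le\Delta$; in particular, $|\E F_0|\le\Delta$. For $r>0$,
$$|F_0^2-z^2|\le r|F_0-z|+(|F_0|+|z|)^2\,\mathbf 1_{\{|F_0|+|z|>r\}}.$$
Taking $r=C\sqrt{\log(e/\Delta)}$ and using \eqref{conc}, we obtain
\begin{equation}\label{variance}
1/\lambda_1\ge\Var_\mu(F_0)\ge1-C\Delta\sqrt{\log(e/\Delta)}.
\end{equation}
It remains to let $\Delta\downarrow\Spl(M)$; the case $\Spl(M)=1$ is trivial. \qed

\subsection{Optimality of the exponent (Theorem \ref{main}/(iii))}\label{example}
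Fix a smooth even function $b$ with $|b'|\le1$, equal to $0$ on $[-3,3]$ and to $1$ outside $(-7,7)$. For small $\alpha>0$, let $M_\alpha=\R\times S^2$ carry the metric
$$g={\rm d}t^2+r(t)^2g_{S^2},\qquad r(t)=\tfrac12e^{\alpha b(t)}.$$
Let $\mu$ be the product of the centered Gaussian measure of variance $1/\lambda$, where $\lambda=1+2\alpha^2$, and the uniform probability measure ${\rm d}\omega$ on $S^2$. Then $V=\lambda t^2/2+2\log r+{\rm const}$. The eigenvalues of ${\rm Ric}+\nabla^2V$ are $\lambda-2\alpha^2b'^2\ge1$ in the $t$-direction and $4+O(\alpha)$ in the spherical directions. Thus \eqref{BE} holds.

The function $t$ is an eigenfunction with eigenvalue $\lambda$. Separating off the spherical averages shows that the Rayleigh quotient is at least $2$ on the orthogonal complement of $\{1,t\}$. Hence $\lambda_1=1+2\alpha^2$, and it suffices to prove that
\begin{equation}\label{lower}
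\Spl(M_\alpha)\ge c\,\alpha/\sqrt{\log(1/\alpha)}.
\end{equation}
Consider a $\Delta$-matching of $M_\alpha$ with any $Y\times\Gamma^1$. We may assume $0<\Delta\le\alpha$. Put $\Delta'=\Delta\sqrt{\log(e/\Delta)}+\alpha^2$. We shall show that $\alpha\le C\Delta'$, which implies \eqref{lower}.

\textit{Step 1: the Gaussian coordinate.} Take $F_0$ as in \eqref{variance}, and write $F_0=\E F_0+\beta t+F_1$ with $\beta\in\R$ and $F_1\perp1,t$. After changing the sign of $z$ if necessary, $\beta\ge0$. We have
$$\beta^2+2\|F_1\|_2^2\le\|\nabla F_0\|_2^2\le1,\qquad\beta^2+\|F_1\|_2^2\ge\Var_\mu(F_0)\ge1-C\Delta'.$$
Thus $\|F_1\|_2^2\le C\Delta'$ and $\beta\ge1-C\Delta'$. Since $\beta=\E\,\partial_tF_0$ and $\partial_tF_0\le1$, we get $\E|1-\partial_tF_0|\le C\Delta'$. Let $\zeta(\omega)=\E[F_0\,|\,\omega]$. The Gaussian $L^1$-Poincar\'e inequality in $t$ and the bound on $F_1$ give
\begin{equation}\label{zeta}
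\E|z-t-\zeta(\omega)|\le C\Delta',\qquad\int\zeta^2\dd\omega\le C\Delta'.
\end{equation}
As $\zeta$ is $1$-Lipschitz on $S^2$, we also have $\|\zeta\|_\infty=o(1)$ as $\alpha\to0$.

\textit{Step 2: a translation invariant quantity.} Fix a Lipschitz function $\chi\ge0$, supported in $[-1/40,1/40]$, with integral one. For $T\in\{0,\pm10\}$, let $\chi_T(z)=\chi(z-T)/\Phi'(z)$. With tildes denoting an independent copy, put
$$\Lambda=\sup_{F\in\Lip(Y\times\Gamma^1)}\E\big[\chi_T(z)\chi_T(\tilde z)\min\{|F(y,z)-F(\tilde y,\tilde z)|,2\}\big].$$
This number does not depend on $T$, since translations in $z$ are isometries. By the matching property and \eqref{zeta}, it changes by at most $C\Delta'$ if we replace $z$ by $t+\zeta(\omega)$ and take the supremum over $\Lip(M_\alpha)$.

After this replacement only points with $t=T+s$, $s\in J:=[-1/20,1/20]$, contribute. This region has diameter less than $2$. It is isometric to $J\times r(T)S^2$, because a path between two of its points that leaves $\{|t-T|\le3\}$ has length greater than $2$. The measure $\chi_T(t+\zeta)\mu$ equals
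$$\chi(s+\zeta)\big(1+(T+s)\zeta+O(\zeta^2+\alpha^2)\big)\dd s\dd\omega.$$
Let $\mathfrak n_T$ be the measure on $(J\times S^2)^2$ with density $\chi(s+\zeta)\chi(\tilde s+\tilde\zeta)\big(1+(T+s)\zeta+(T+\tilde s)\tilde\zeta\big)$, and set
$$\Lambda(r,T)=\sup_{F\in\Lip(J\times rS^2)}\int|F(s,\omega)-F(\tilde s,\tilde\omega)|\dd\mathfrak n_T.$$
By \eqref{zeta}, $|\Lambda-\Lambda(r(T),T)|\le C\Delta'$ for $T\in\{0,\pm10\}$. Since $\mathfrak n_T$ is affine in $T$, the function $\Lambda(r,\cdot)$ is convex. Averaging over $T=\pm10$ therefore gives
\begin{equation}\label{upper}
\Lambda(e^\alpha/2,0)\le\Lambda(1/2,0)+C\Delta'.
\end{equation}

\textit{Step 3: dependence on the radius.} The density of $\mathfrak n_0$ is $1+o(1)$ times that of a probability measure with uniform $(\omega,\tilde\omega)$-marginal. The test function $\omega_1/2$ gives $\Lambda(1/2,0)\ge1/3-o(1)$. If $F\in\Lip(J\times\frac12S^2)$, then $e^\alpha F(e^{-\alpha}s,\omega)$ belongs to $\Lip(J\times\frac{e^\alpha}2S^2)$ and differs from $e^\alpha F$ by at most $(e^\alpha-1)/20$. Consequently,
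$$\Lambda(e^\alpha/2,0)-\Lambda(1/2,0)\ge(e^\alpha-1)\big(\tfrac13-\tfrac1{10}-o(1)\big)\ge\alpha/5.$$
Together with \eqref{upper}, this yields $\alpha\le C\Delta'$. \qed

\section{Deficit estimates: proof of Theorem \ref{deficits}}\label{sec4}

\subsection{Isoperimetric inequality (Theorem \ref{deficits}/(i))}
Following Mai and Ohta \cite{MO}, we relate isoperimetry to the spectral gap through the variances of the needles. The function ${\sf k}(v)=v/\log(e/v)$ is increasing and convex on $[0,1]$.

\begin{proposition}\label{line}
Let $\rho=e^{-U}$ be a probability density on an open interval, with $U''\ge1$ and variance $1-v$. Every Borel set of $\rho$-measure $p\in(0,1)$ has boundary measure at least
$$\II(p)\Big(1+\frac{c\,{\sf k}(v)}{1+\Phi^{-1}(p)^2}\Big).$$
\end{proposition}

\begin{proof}
Half-lines are isoperimetric for log-concave densities \cite{Bobkov}. It thus suffices to bound $\rho(t_0)$ from below, where $t_0$ divides the mass into $p$ and $1-p$. Comparing $U$ with its tangent parabola at $t_0$, we obtain, after a translation, a number $Z\in(0,1]$ such that $Z\rho\le\Phi'$ with equality at $t_0$.

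The measure $\gamma-Z\rho$ lies between $0$ and $\gamma$ and has mass $1-Z$. Its second moment, and hence also the square of its first moment, is at most $C(1-Z)\log(e/(1-Z))$. Computing the variance of $\rho$ when $Z\ge1/2$, and using $v\le1$ otherwise, we get the same bound for $v$. Hence $1-Z\ge c\,{\sf k}(v)$.

Each half-line bounded by $t_0$ has Gaussian measure at least $Z$ times its $\rho$-measure. Since $\II$ is concave and symmetric about $1/2$, it follows that $Z\rho(t_0)=\II(\Phi(t_0))\ge\II(Zq)$ for some $q\in\{p,1-p\}$. The identity $\II\II''=-1$ and the bound $\II(r)\le Cr\sqrt{\log(e/r)}$ give
$$-\Big(\frac{\II(r)}r\Big)'=\frac1{r^2}\int_0^r\frac{t}{\II(t)}\dd t\ge\frac c{r\sqrt{\log(e/r)}}.$$
Integrating from $\max\{Z,1/2\}q$ to $q$, and writing $\bar p=\min\{p,1-p\}$, we obtain
$$\rho(t_0)-\II(p)\ge\frac{c(1-Z)q}{\sqrt{\log(e/q)}}\ge\frac{c\,{\sf k}(v)\,\bar p}{\sqrt{\log(e/\bar p)}}.$$
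The claim follows from $\II(p)\asymp\bar p\sqrt{\log(e/\bar p)}$ and $1+\Phi^{-1}(p)^2\asymp\log(e/\bar p)$.
\end{proof}

Let $\mu(A)=p$, and apply Theorem \ref{needles} on $M$ with $\phi=\mathbf 1_A-p$. (If $\dim M=1$, then $M=\R$, and we regard it as a single needle with $\psi(t)=t$.) Almost every piece is a needle with $\mu_I(A)=p$. If $1-v_I$ denotes its variance, then
$$\int(1-v_I)\,q({\rm d}I)\le\Var_\mu(\psi)\le1/\lambda_1.$$
By Fatou's lemma, $\mu^+(A)$ is at least the integral of the boundary measures on the needles. Proposition \ref{line} and Jensen's inequality now give
\begin{equation}\label{iso}
\mu^+(A)\ge\II(p)\Big(1+\frac\kappa{1+\Phi^{-1}(p)^2}\Big),\qquad\kappa:=c\,{\sf k}(1-1/\lambda_1)\le1.
\end{equation}
By \eqref{split}, we have $\kappa\ge c\,{\sf S}$. \qed

\subsection{Talagrand and log-Sobolev inequalities (Theorem \ref{deficits}/(ii))}
Define $S:\R\to\R$ by $S(0)=0$ and $S'(x)=(1+\frac\kappa{1+x^2})^{-1}$. By \eqref{iso}, the nondecreasing function $r\mapsto S(\Phi^{-1}(\mu(A_r)))$ has derivative at least one a.e.\ where it is finite. Thus, for $x\le x'$,
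\begin{equation}\label{enlarge}
\mu(A)\ge\Phi(x),\quad r>S(x')-S(x)\quad\Longrightarrow\quad\mu(A_r)\ge\Phi(x').
\end{equation}

For a measurable function $F$ on $M$, let $F^*(x)=\inf\{t:\mu(F\le t)\ge\Phi(x)\}$. This nondecreasing function has the same law under $\gamma$ as $F$ has under $\mu$. If $F$ is bounded and Lipschitz, we apply \eqref{enlarge} to $A=\{F\le F^*(x)\}$. It follows that $F^*$ is Lipschitz, and that the Hopf--Lax semigroup ${\bf Q}_tF=\inf_y\{F(y)+d(\cdot,y)^2/(2t)\}$ satisfies
\begin{equation}\label{HL}
({\bf Q}_tF)^*(x')\le F^*(x)+\frac{(S(x')-S(x))^2}{2t},\qquad x\le x'.
\end{equation}
It remains to show that both deficits are at least $c\kappa\|f-1\|_1^2$.

\textit{Talagrand's inequality.} Let $T$ be the monotone map that pushes $\gamma$ to $f^*\gamma$. Since $f^*$ is nondecreasing, $T(x)\ge x$. The Hardy--Littlewood rearrangement inequality and \eqref{HL} give
$$\int{\bf Q}_1F\dd\nu-\int F\dd\mu\le\int\big(({\bf Q}_1F)^*\circ T-F^*\big)\dd\gamma\le\frac12\int(S\circ T-S)^2\dd\gamma.$$
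By Kantorovich duality, $W_2^2(\nu,\mu)\le\int(S\circ T-S)^2\dd\gamma$. On the other hand, the Gaussian Talagrand inequality gives $2D(\nu\|\mu)=2D(f^*\gamma\|\gamma)\ge\int(T(x)-x)^2\dd\gamma$. Since $1-S'\ge\frac\kappa2(\Phi')^2$, the Cauchy--Schwarz inequality yields
$$\delta^{\sf Tal}(\nu)\ge\frac12\int(T(x)-x)\int_x^{T(x)}(1-S'(t))\dd t\dd\gamma(x)\ge\frac\kappa4\Big(\int(\Phi\circ T-\Phi)\dd\gamma\Big)^2.$$
The last integral equals $\int\Phi\,(f^*-1)\dd\gamma=\int_0^1B(p)\dd p$, where $B(p)=\int_{-\infty}^{\Phi^{-1}(p)}(1-f^*)\dd\gamma$. The function $B$ is concave, vanishes at $0$ and $1$, and has maximum $\frac12\|f-1\|_1$. Its integral is therefore at least $\frac14\|f-1\|_1$, as required.

\textit{The log-Sobolev inequality.} By density in $W^{1,2}(\mu)$ and lower semicontinuity of the entropy, we may assume that $F=\sqrt f$ is bounded and Lipschitz. As $t\to0^+$, the functions $(F-{\bf Q}_tF)/t$ converge boundedly a.e.\ to $|\nabla F|^2/2$. At a point $x'$ where $F^*$ is differentiable, take $x=x'-t(F^*)'(x')/S'(x')^2$ in \eqref{HL}. This gives
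$$\liminf_{t\to0^+}\frac{F^*(x')-({\bf Q}_tF)^*(x')}t\ge\frac{(F^*)'(x')^2}{2S'(x')^2}.$$
The quotients on the left are nonnegative, so Fatou's lemma implies $\int|\nabla F|^2\dd\mu\ge\int((F^*)'/S')^2\dd\gamma$. Applying the Gaussian log-Sobolev inequality to $F^*$, we obtain
$$\delta^{\sf LSI}(\nu)\ge4\kappa\int\frac{(F^*)'(x)^2}{1+x^2}\dd\gamma.$$
Finally, $\min\{\Phi,1-\Phi\}\le C\Phi'/\sqrt{1+x^2}$ and $f^*=(F^*)^2$. By the Cauchy--Schwarz inequality,
$$\|f-1\|_1\le2\int|f^*-f^*(0)|\dd\gamma=2\int(f^*)'\min\{\Phi,1-\Phi\}\dd x\le C\Big(\int\frac{(F^*)'(x)^2}{1+x^2}\dd\gamma\Big)^{1/2}.$$
This completes the proof. \qed

\subsection{Optimality of the power (Theorem \ref{deficits}/(iii))}
On the manifold $M_\alpha$ of \S\ref{example}, let $\nu$ have density proportional to $e^t$ with respect to $\mu$. This shifts the law of $t$ by $1/\lambda$. Hence $\|f-1\|_1\ge c$, $D(\nu\|\mu)=1/(2\lambda)$ and $W_2(\nu,\mu)=1/\lambda$. Therefore
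$$\delta^{\sf LSI}(\nu)=\frac12-\frac1{2\lambda}\le\alpha^2,\qquad\delta^{\sf Tal}(\nu)=\frac1{2\lambda}-\frac1{2\lambda^2}\le\alpha^2.$$
In view of \eqref{lower}, letting $\alpha\to0$ rules out every power of $\Spl(M)$ smaller than $2$, for either deficit. \qed

\end{document}
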